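# Sound Attenuation and Heat Transfer in Disordered Solids: exact low-frequency laws beyond weak Disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** The thermal conductivity of glasses is often obtained by inserting a mean-free path into a kinetic formula. We derive the attenuation law and the kinetic formula from the equations of motion, for stable three-dimensional harmonic networks with independent random masses and stiffnesses of any finite contrast. Sound of frequency $\omega$ stays coherent up to times $\omega^{-4+\varepsilon}$, whereas homogenization theory had reached $\omega^{-5/2+\varepsilon}$. Its scattering rate follows the Rayleigh law, with a coefficient that we give exactly. With a mode linewidth $\eta$, the conductivity is asymptotic to an explicit multiple of $T^3/\eta$ for $\eta\ll T\le\eta^{1/4+\delta}$. At every fixed temperature it diverges at least as $\eta^{-1/4+\delta}$. Harmonic disorder of this kind therefore gives no bulk $T^2$ law. That law is recovered, with its prefactor, when the damping by two-level systems is added.

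**Résumé.** Nous établissons la loi de Rayleigh, avec son coefficient exact, pour des réseaux harmoniques stables de dimension trois et de contraste fini quelconque. Nous obtenons aussi leur conductivité thermique à basse température, et démontrons qu'elle diverge lorsque la largeur des modes tend vers zéro.

## 1. Introduction

In an insulating glass, heat travels through atomic vibrations. The measured conductivity grows roughly as $T^2$, levels off near 10 K, and then rises again [1]. In a recent review [2], Tanguy relates this whole curve to the harmonic eigenmodes. The final rise is attributed to the *diffusons* of Allen and Feldman [3]. The low-temperature part is attributed to the *propagons*: a simulated mean-free path, inserted into the kinetic formula, gives a curve that can be fitted by $T^2$.

This interpretation depends on the attenuation of the longest waves. A Rayleigh law $\Gamma\propto\omega^4$ follows from perturbation theory [4] and from the self-consistent theory of fluctuating elasticity [5]. At realistic disorder, non-affine motion strongly affects its coefficient [6]. Simulations relate this coefficient to the fluctuations of the elastic moduli, up to a fitted constant [7]. A logarithmic correction has also been reported, and ascribed to long-range correlations [8]. If the Rayleigh law holds, the kinetic integral diverges at low frequency, as has long been noticed [9, 10]. Fiorentino et al. [11] concluded that the Allen–Feldman conductivity of a bulk glass is infinite. Their argument, supported by numerics, takes the Lorentzian line shape, the $\omega^4$ law and the kinetic formula as inputs.

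Proofs are available for chains [12]. In higher dimension, the scattering time has been reached when the disorder tends to zero, for lattices with random masses [13] and for the Anderson model [14]. At finite contrast, the longest times known to us come from the homogenization of scalar waves by Duerinckx, Gloria and Ruf [15, 16]. Their estimates hold sample by sample in the continuum, and stop at $t\sim\omega^{-5/2}$ in three dimensions. This is too short for the thermal problem. The waves that remain ballistic until a time $t$ contribute about $\omega^3t$ to the conductivity, so one has to go beyond $t=\omega^{-3}$.

We reach here $t=\omega^{-4+\varepsilon}$, in mean square over the disorder, for vector vibrations and any finite contrast. Several tools are borrowed. Combining a local energy estimate with a concentration inequality is the "buckling" argument of stochastic homogenization [17]. Lowering the linewidth step by step comes from random matrix theory [18], and concentration of the resolvent is central in [14]. The martingale of part 3 was used for static conductances in [19]. What is new is to apply these tools directly to the oscillating response, which removes the need for higher-order correctors.

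We first show that long waves remain coherent (part 2), and then compute their attenuation (part 3). The thermal conductivity follows (part 4). The scope and limits of the results are discussed last (part 5).

## 2. Coherent vs. Scattered vibrations in a disordered network

### 2.1. The network and its response

We set $\hbar$, $k_B$ and the lattice spacing to 1. Atom $x\in\mathbb Z^3$ has mass $m_x$ and displacement $u(x)\in\mathbb C^3$. Let $\mathcal E$ be a finite set of bonds containing the three unit vectors, and let $\nabla u(x)=(u(x+e)-u(x))_{e\in\mathcal E}$. The equation of motion is
$$M\ddot u=-Ku,\qquad K=\nabla^*A\nabla ,$$
where $M$ multiplies by $m_x$ and $A$ by a real symmetric matrix $A_x$.

The pairs $\xi_x=(m_x,A_x)$ are independent and identically distributed in a compact set, on which $m_x>0$. We write $\bar m=\mathbb E m_0$. The network is assumed stable: there is $c_0>0$ such that, for every configuration and every $u\in\ell^2$,
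$$\langle u,Ku\rangle\ge c_0\|\nabla u\|^2. \tag{1}$$
An example is the cubic lattice with central springs between first and second neighbours, with stiffnesses in any interval $[k_-,k_+]\subset(0,\infty)$.

The response at frequency $\omega$, observed during a time $1/\eta$, is
$$G=(K-z^2M)^{-1},\qquad z=\omega+i\eta .$$
It satisfies $G^T=G$. We fix $0<\varepsilon<1/2$ and work, for small $\omega$, in the range
$$\mathcal Z=\{\omega^{4-\varepsilon}\le\eta\le\omega\}.$$

We write $|\cdot|$ for Euclidean norms, $\|\cdot\|$ for $\ell^2$ or operator norms, and $\|\cdot\|_p$ for the $L^p$ norm over the disorder. Constants in $\lesssim$ do not depend on $z$. The notation $Y\prec\Phi$, or $Y=O_\prec(\Phi)$, means $\|Y\|_p\le C_{p,\delta}\,\omega^{-\delta}\Phi$ for all $p<\infty$ and $\delta>0$, uniformly in the other parameters. Such bounds can be multiplied, by Hölder's inequality. They also survive a maximum over $\omega^{-C}$ terms.

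It is convenient to group displacement and strain into $\mathcal Du=(\omega u,\nabla u)$. Then $K-z^2M=\mathcal D^*W\mathcal D$, where $W_x=\mathrm{diag}(-z^2m_x/\omega^2,A_x)$ is bounded. The spectral theorem and (1) give, for $G$ and for $G^*$,
$$\|G\|\lesssim\frac1{\omega\eta},\qquad\|\mathcal DG\|\lesssim\frac1\eta,\qquad\|\mathcal DG\mathcal D^*\|+\|KG\|\lesssim\frac\omega\eta. \tag{2}$$
Since $\mathrm{Im}\,z^2\ge\omega^5$, the Combes–Thomas estimate [20] gives
$$|G(x,y)|\lesssim\omega^{-5}e^{-c\omega^5|x-y|}. \tag{3}$$

A superscript $y$ means that $\xi_y$ is replaced by an independent copy $\xi_y'$. For a bounded deterministic force $f$, let $u=Gf$ and $U=\mathcal Du$. The resolvent identity reads
$$u(x)-u^y(x)=-(G\mathcal D^*)(x,y)\,(W_y-W_y')\,U^y(y). \tag{4}$$
We will also use the moment form of the Efron–Stein inequality [21, Theorem 2]:
$$\|Z-\mathbb EZ\|_p\le C_p\Big\|\Big(\sum_y|Z-Z^y|^2\Big)^{1/2}\Big\|_p,\qquad p\ge2. \tag{5}$$
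It extends to infinitely many variables by conditioning on boxes. It extends to Hilbert-valued $Z$ by applying it to $|Z-\mathbb EZ|$, whose mean is controlled by the case $p=2$.

### 2.2. Fluctuations of the local strain

At finite contrast the local strain has fluctuations of order one, however low the frequency. The first lemma bounds it by its spatial averages, with a small gain $\ell^{-\alpha}$. Let $S$ be the average over the cube of side $2\ell+1$ around each site, and put
$$\chi(x)=(1+|x|)^{-\alpha}e^{-\alpha|x|/\ell},\qquad\|\chi\|\lesssim\ell^{3/2-\alpha}.$$
In the two lemmas below, the components of $f$ and $u$ may take values in a Hilbert space.

**Lemma 1.** *There are $\alpha\in(0,1)$ and $c>0$ such that, for integers $1\le\ell\le c/\omega$, every bounded solution of $(K-z^2M)u=f$ satisfies*
$$|U(0)|\lesssim\|\chi SU\|+\ell\|\chi f\|. \tag{6}$$

*Proof.* Put $w=u-Su$, $\rho=(1+|x|)^{-1}+\ell^{-1}$, $D=\|\nabla(\chi w)\|$ and $P=\|\rho\chi w\|$. Along a bond, the relative change of $\chi$ is $O(\alpha\rho)$. Hence $\chi\nabla w$ and $\chi^{-1}\nabla(\chi^2w)$ both differ from $\nabla(\chi w)$ by at most $C\alpha P$ in norm, with $C$ independent of $\alpha$.

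On $|x|\le4\ell$ we bound $P$ by Hardy's inequality on $\mathbb Z^3$, $\|g/(1+|x|)\|\lesssim\|\nabla g\|$. For $|x|>4\ell$, $w(x)$ is an average of sums of at most $3\ell$ gradients, taken at sites where $\chi$ is comparable to $\chi(x)$. Therefore
$$P\le C(D+\|\chi\nabla u\|),\qquad\|\chi\nabla u\|\le\|\chi S\nabla u\|+D+C\alpha P .$$
For small $\alpha$ it follows that $P+\|\chi\nabla u\|\le C(D+\|\chi S\nabla u\|)$.

Next, $Kw=h-\nabla^*AS\nabla u$ with $h=f+z^2Mu$. Pairing with $\chi^2w$ and using (1) gives
$$c_0D^2\le C\alpha P(D+P)+\ell\|\chi h\|P+C\|\chi S\nabla u\|(D+P).$$
For small $\alpha$ we conclude that
$$P+\|\chi\nabla u\|\lesssim\|\chi S\nabla u\|+\ell\|\chi f\|+\ell\omega^2\|\chi u\|.$$
Finally $\omega\|\chi u\|\le\omega\|\chi Su\|+\omega\ell P$, so the last term is absorbed when $\omega\ell$ is small. This bounds $\|\chi U\|\ge|U(0)|$. ∎

The sensitivity of a wave to a single site is measured by the stationary field
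$$\Theta(x)=\omega\Big(\sum_y|(\mathcal DG)(x,y)|^2\Big)^{1/2}.$$
Until part 2.4 we work on a subset of $\mathcal Z$ on which
$$\Theta\prec\omega^\beta\quad\text{for some }0<\beta\le\alpha/5. \tag{7}$$

*This holds on the line $\eta=\omega$.* Apply (6) to the $\ell^2$-valued force $f(x)=\delta_x$, for which $u(x)=G(x,\cdot)$ and $\Theta=\omega|U|$. By (2), $|SU|\lesssim\ell^{-3/2}/\omega$. Hence $\Theta\lesssim\ell^{-\alpha}+\omega\ell^{5/2}$, and we choose $\ell\simeq\omega^{-1/5}$.

**Lemma 2.** *Under (7), every bounded deterministic force gives*
$$U(x)\prec\Phi_0:=\sup_y|\mathbb EU(y)|+\sup_y|f(y)| .$$

*Proof.* Let $R=\mathcal DG\mathcal D^*$. Pairing the equation for $G\mathcal D^*F$ with its solution gives, for $F\in\ell^2$,
$$\|RF\|\lesssim\|F\|+\omega\|G\mathcal D^*F\|. \tag{8}$$
Take for $F$ the kernel of $S$ centred at $x$. Since $R^T=R$,
$$\Big(\sum_y|(SR)(x,y)|^2\Big)^{1/2}\lesssim\ell^{-3/2}+S\Theta(x)\prec\ell^{-3/2},$$
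provided $\ell\simeq\omega^{-\delta}$ with $0<\delta\le2\beta/3$.

Suppose that $U\prec\Phi$ uniformly in space. Then $U^y(y)\prec\Phi$, because it has the law of $U(y)$. By (4) and (5),
$$SU(x)-\mathbb ESU(x)\prec\ell^{-3/2}\Phi .$$
Here we took the maximum of $|U^y(y)|$ over $|y-x|\le\omega^{-6}$, and discarded the other sites by (3). Lemma 1, centred at any site, now gives
$$U\prec\ell^{5/2}\Phi_0+\ell^{-\alpha}\Phi .$$
By (3) we may start from $\Phi=\omega^{-20}\Phi_0$. Finitely many iterations give $U\prec\ell^{5/2}\Phi_0$, and $\delta$ is arbitrarily small. ∎

### 2.3. Plane waves and non-affine strain

Let $\tau_x$ be the shift of the disorder. On fields $e^{ik\cdot x}\varphi\circ\tau_x$, with $k\in[-\pi,\pi]^3$ and $\varphi\in L^2$, the operators act as
$$\nabla_k\varphi=(e^{ik\cdot e}\varphi\circ\tau_e-\varphi)_e,\qquad K_k=\nabla_k^*A_0\nabla_k,\qquad G_k=(K_k-z^2m_0)^{-1}.$$
Scalar products now include the expectation. Truncating such fields to large boxes shows that (1), and hence (2), also hold for these operators.

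The averaged response is the $3\times3$ matrix
$$\bar G(k)=\sum_y\mathbb EG(0,y)e^{ik\cdot y}=\mathbb E[G_k1].$$
Its imaginary part is positive definite, so we may define
$$\Lambda=\bar G^{-1},\qquad\psi_k=G_k\Lambda,\qquad\Psi_k=(\omega\psi_k,\nabla_k\psi_k).$$
For a unit vector $b$, $\psi_kb$ is the wave whose coherent part is $\mathbb E\psi_kb=b$. Its variance is the relative intensity of the scattered part. Since $(K_k-z^2m_0)\psi_k=\Lambda$ is deterministic,
$$\langle b,\Lambda b\rangle=\langle\nabla_k\psi_kb,A_0\nabla_k\psi_kb\rangle-z^2\,\mathbb E[m_0|\psi_kb|^2]. \tag{9}$$
From (4), (5) and stationarity,
$$\mathrm{Var}(\psi_kb)\lesssim\omega^{-2}\,\mathbb E\big[\Theta(0)^2|\Psi_k^0b|^2\big]. \tag{10}$$

Write $\langle k\rangle=\omega+|k|$. Averaging the equation for $\psi_k$ gives $|\Lambda|\lesssim\langle k\rangle\|\Psi_k\|_2$. Lemma 2 then gives $\Psi_k\prec\langle k\rangle+\|\Psi_k\|_2$. With (7), (9) and (10),
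$$\|\Psi_k\|_2^2\lesssim\langle k\rangle\|\Psi_k\|_2+\omega^2+o(1)\big(\langle k\rangle+\|\Psi_k\|_2\big)^2 .$$
Consequently
$$\|\Psi_k\|_2\lesssim\langle k\rangle,\qquad\Psi_k\prec\langle k\rangle,\qquad\|\psi_k-1\|_2\prec\omega^{\beta-1}\langle k\rangle. \tag{11}$$
The first term of (9) is at least $c_0|\mathbb E\nabla_k\psi_kb|^2\gtrsim|k|^2$. Thus, for a large constant $C_1$,
$$|\bar G(k)|\lesssim|k|^{-2}\qquad(|k|\ge C_1\omega). \tag{12}$$

Longer waves follow the static deformation of the network. Denote by $k\otimes b=((k\cdot e)b)_e$ an affine strain, and by $\mathcal P$ the $L^2$ closure of the gradients $\nabla_0\varphi$. For an affine strain $F$, the Lax–Milgram theorem gives a unique relaxed strain $\Pi F$ such that
$$\Pi F\in F+\mathcal P,\qquad\nabla_0^*A_0\,\Pi F=0 .$$
The difference $\Pi F-F$ is the non-affine strain.

**Lemma 3.** *Under (7), uniformly for $|k|\lesssim\omega$,*
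$$\|\psi_kb-b\|_4=o(1),\qquad\|\nabla_k\psi_kb-i\Pi(k\otimes b)\|_4=o(\omega).$$

*Proof.* The first claim follows from (11) and $\|\cdot\|_4\le\|\cdot\|_2^{1/4}\|\cdot\|_6^{3/4}$.

For the second, put $F=ik\otimes b/\omega$, $g=(\psi_kb-b)/\omega$ and $Y=\nabla_k\psi_kb/\omega$. By (11) and $\nabla_k-\nabla_0=O(\omega)$,
$$Y\prec1,\qquad\omega\|g\|_2+\|Y-F-\nabla_0g\|_2\prec\omega^\beta .$$
Testing the equation for $\psi_k$ against any centred $h$ gives
$$|\langle\nabla_0h,A_0Y\rangle|\lesssim\omega\|h\|_2. \tag{13}$$

Let $(g_0,Y_0)=(g,Y)$. For $j\ge1$, let $(g_j,Y_j)$ be the same objects for $z_j=(1+i)\omega_j$ and $k_j=2^{-j}k$, where $\omega_j=2^{-j}\omega$. They share the same $F$, and (7) holds at each $z_j$. Use (13) for $Y_j$ and for $Y_{j+1}$, with $h=g_j-g_{j+1}$, and subtract. Stability gives
$$\|\nabla_0h\|_2^2\prec\omega_j^\beta\,(1+\|\nabla_0h\|_2).$$
Hence $\|Y_j-Y_{j+1}\|_2\prec\omega_j^{\beta/2}$, and by interpolation $\|Y_j-Y_{j+1}\|_4\prec\omega_j^{\beta/8}$.

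The sequence therefore converges in $L^4$, to a limit at distance $o(1)$ from $Y$. This limit lies in $F+\mathcal P$, and by (13) it solves the static equation. It is thus $\Pi F$. ∎

The relaxed acoustic tensor $\bar A(k)$ is defined by
$$b'\cdot\bar A(k)b=\mathbb E[(k\otimes b')\cdot A_0\Pi(k\otimes b)]=\mathbb E[\Pi(k\otimes b')\cdot A_0\Pi(k\otimes b)].$$
Lemma 3 and the lower bound used for (12) show that $\bar A(k)\gtrsim|k|^2$. For a unit vector $n$, we write its eigenvalues as $\bar m\,c_a(n)^2$, with orthonormal polarizations $b_a(n)$, $a=1,2,3$. The group velocities $v_a=\partial_k(c_a|k|)$ exist in almost every direction.

### 2.4. Coherence up to the Rayleigh time

**Theorem 1.** *Condition (7) holds on all of $\mathcal Z$. More precisely, with $\theta=\omega^4/\eta+\omega^2$,*
$$\Theta^2\prec\theta,\qquad\mathrm{Var}(\psi_kb)\prec\theta\,\langle k\rangle^2/\omega^2. \tag{14}$$

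For $|k|\lesssim\omega$, the scattered intensity is thus negligible up to the time $1/\eta=\omega^{-4+\varepsilon}$.

*Proof.* We first show that (7) implies (14). Let $|k|\le C_1\omega$, and write $\partial_j=\partial/\partial k_j$. Differentiating $G_k$ gives
$$\langle b',\partial_j\Lambda\,b\rangle=\langle\psi_k'b',(\partial_jK_k)\psi_kb\rangle ,$$
where $\psi_k'=\overline{\psi_{-k}}$ is the wave at $\bar z$. Lemma 3 applies to both waves. Together with (9), it gives $\Lambda=H-2i\omega\eta(\bar m+o(1))$, where $H$ is Hermitian and
$$H=\bar A(k)-\bar m\,\mathrm{Re}\,z^2+o(\omega^2),\qquad\partial_jH=\partial_j\bar A(k)+o(\omega). \tag{15}$$
In particular,
$$\bar G=(H-2i\bar m\omega\eta)^{-1}(1+o(1)). \tag{16}$$

For a small constant $c_1$, we get $|\bar G|\lesssim\omega^{-2}$ on $|k|\le c_1\omega$. On $c_1\omega\le|k|\le C_1\omega$, the radial derivative of $H$ is $\gtrsim\omega$ as a matrix. Each ordered eigenvalue of $H$ therefore grows at least at this rate along every ray. Integrating (16) along rays, and using (12) for the other wave vectors, we obtain
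$$\int_k|\bar G|^2\lesssim\frac1\eta,\qquad\int_k\langle k\rangle^2|\bar G|^2\lesssim\frac\theta{\omega^2},\qquad\text{where }\int_k=\int\frac{d^3k}{(2\pi)^3}. \tag{17}$$

Now apply Lemma 2 to the $\ell^2$-valued force $f(x)=\delta_x$. By Plancherel's identity, $|\mathbb EU|^2$ is bounded by a multiple of the second integral in (17). Hence $\Theta^2\prec\theta$. The variance bound follows from (10) and (11).

It remains to propagate (7) from the line $\eta=\omega$. For $z'=\omega+i\eta'$ with $\eta'\le\eta$, and real $\lambda$, one has $|\lambda^2-z^2|\le(\eta/\eta')^2|\lambda^2-z'^2|$. The spectral theorem then gives $\Theta(z')\lesssim(\eta/\eta')^2\Theta(z)$.

Suppose that (14) holds for $\omega^t\le\eta\le\omega$, with $t\le4-\varepsilon$. Then $\Theta\prec\omega^{\varepsilon/2}$ there, so $\Theta\prec\omega^{\varepsilon/4}$ down to $\eta=\omega^{t+\varepsilon/8}$. Thus (7), and with it (14), holds on this larger part of $\mathcal Z$. Starting from $t=1$, finitely many steps cover $\mathcal Z$. ∎

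## 3. Harmonic attenuation of sound

### 3.1. Sums over the resonant waves

Both the attenuation and the conductivity are carried by a thin shell of wave vectors, around $c_a|k|=\omega$. We choose $c_1$ and $C_1$ so that $c_1<1/c_a<C_1$ for all branches and directions, and define
$$I=\sum_a\int_{S^2}\frac{|v_a(n)|^2}{c_a(n)^3}\,dn .$$

**Lemma 4.** *Let $\omega\to0$ and $\eta/\omega\to0$ in $\mathcal Z$. For every continuous matrix function $F$, with integrals over $|k|\le C_1\omega$,*
$$\eta\int_k\mathrm{tr}\big[F(k/\omega)\bar G^*\bar G\big]\to\frac1{32\pi^2\bar m^2}\sum_a\int_{S^2}\frac{b_a\cdot F(n/c_a)b_a}{c_a^3}\,dn, \tag{18}$$
$$\eta^3\sum_j\int_k\big|\bar G^*\,\partial_j\bar A\,\bar G\big|^2\to\frac I{64\pi^2\bar m^2}. \tag{19}$$

*Proof.* The inner ball, where $|\bar G|\lesssim\omega^{-2}$, is negligible. Elsewhere write $k=\omega rn$, $h(r)=H/\omega^2$, $\nu=2\bar m\eta/\omega$ and
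$$L_\nu(\mu)=\frac{\nu}{\pi(\mu^2+\nu^2)} .$$
By (16), $\bar G^*\bar G$ and $\bar G\bar G^*$ equal $\pi\omega^{-4}\nu^{-1}L_\nu(h)$, up to a relative error $o(1)$ in norm. By (15),
$$h\to h_0=r^2\bar A(n)-\bar m,\qquad h'=\frac2r(h+\bar m)+o(1).$$
The ordered eigenvalues $\mu_i(r)$ of $h$ have slopes bounded below. Hence $\int L_\nu(\mu_i)\,dr$ and $\nu\int L_\nu(\mu_i)^2dr$ are bounded uniformly in $n$, and we may take limits ray by ray.

Let $\phi(\mu)=\pi^{-1}\arctan(\mu/\nu)$. In an eigenbasis of $h$, the entries of $\frac d{dr}\phi(h)$ are those of $h'$ multiplied by
$$\int_0^1L_\nu\big(t\mu_i+(1-t)\mu_l\big)\,dt .$$
These factors also have bounded integrals in $r$. Moreover $hL_\nu(h)\to0$ in $L^1(dr)$. It follows that
$$\frac d{dr}\phi(h)-\frac{2\bar m}rL_\nu(h)\to0\quad\text{in }L^1(dr).$$
Since $\phi(h)\to\frac12\mathrm{sign}(h_0)$ boundedly and almost everywhere, we get the weak limit
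$$r^2L_\nu(h)\rightharpoonup\sum_a\frac{b_ab_a^T}{2\bar mc_a^3}\,\delta(r-1/c_a).$$
This is (18).

For (19), take a direction near which the multiplicities of $\bar A$ are constant. This excludes only an algebraic set of measure zero. On the eigenspace of branch $a$, first-order perturbation theory shows that the compression of $\partial_j\bar A(n/c_a)$ is the scalar $2\bar mv_{a,j}$. Near $r=1/c_a$, the eigenvectors of $h$ with small eigenvalue approach this eigenspace, and their slopes $\mu_i'$ approach $2\bar mc_a$. Since $\nu\int L_\nu^2\,d\mu=1/2\pi$,
$$\nu\sum_j\int\mathrm{tr}\big[(\partial_j\bar A(rn)\,L_\nu(h))^2\big]r^2dr\to\frac{\bar m}\pi\sum_a\frac{|v_a|^2}{c_a^3}.$$
The remaining prefactor in (19) is $\eta^3/(8\pi\omega^3\nu^3)=1/(64\pi\bar m^3)$. ∎

### 3.2. The Rayleigh law and its coefficient

Consider a sound wave with direction $n$, polarization $b$ and velocity $c$, so that $k=\omega n/c$. Its energy attenuation rate $\Gamma$ is read from the self-energy:
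$$-\mathrm{Im}\,\langle b,\Lambda(k)b\rangle=\bar m\omega\,(2\eta+\Gamma). \tag{20}$$
A perfect crystal has $\Gamma=0$.

Order the sites lexicographically, and let $\xi_{\le0}$ be the disorder up to the origin. The contribution of one site to the fluctuations of the relaxed moduli is
$$\Delta(F',F)=\mathbb E\big[\,\Pi F'\cdot(A_0-A_0')(\Pi F)^0\ \big|\ \xi_{\le0}\big].$$
This static quantity is bilinear, and it is square integrable by Lemma 3.

**Theorem 2.** *Let $\omega\to0$ with $\omega^{4-\varepsilon}\le\eta\le\omega^{3+\varepsilon}$. Then*
$$\Gamma=(B+o(1))\,\omega^4,\qquad\mathrm{Var}(\psi_kb)=(B+o(1))\,\frac{\omega^4}{2\eta},$$
*where, with $c_a$ and $b_a$ evaluated in the direction $n'$,*
$$B=\frac1{16\pi^2\bar m^2}\sum_a\int_{S^2}\left[\frac{\mathrm{Var}(m_0)\,(b_a\cdot b)^2}{c_a^3}+\frac{\mathbb E\,\Delta(n'\otimes b_a,\,n\otimes b)^2}{c_a^5\,c^2}\right]dn'. \tag{21}$$

*Proof.* Let $u(x)=e^{ik\cdot x}(\psi_kb)\circ\tau_x$. Revealing the sites in order, and using stationarity,
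$$\mathrm{Var}\,u(0)=\sum_x\mathbb E\,\big|\mathbb E[u(x)-u^0(x)\mid\xi_{\le0}]\big|^2 .$$
Since $G^T=G$, we have $\sum_xe^{-iq\cdot x}(G\mathcal D^*)(x,0)=\bar G(q)\Psi_{-q}^T$. Equation (4) and Plancherel's identity therefore give the exact formula
$$\mathrm{Var}\,u(0)=\int_q\mathbb E|\bar G(q)\,t(q)|^2,\qquad t(q)=\mathbb E\big[\Psi_{-q}^T(W_0-W_0')\Psi_k^0b\mid\xi_{\le0}\big].$$

By (11) and (12), the region $|q|>C_1\omega$ contributes $O_\prec(\omega^2)=o(\omega^4/\eta)$. For $|q|\le C_1\omega$, Lemma 3 gives, in $L^2$ and for real unit $b'$,
$$b'\cdot t(q)=-\omega^2(m_0-\bar m)\,b'\cdot b+\Delta(q\otimes b',k\otimes b)+o(\omega^2).$$
The error is negligible by (17), and we apply (18) to the main term. The mass term is even in $q$ and the elastic term is odd, so their cross term integrates to zero. This gives the stated variance.

By (9) and (20), $\Gamma=2\eta\,(\mathbb E[m_0|u(0)|^2]/\bar m-1)$. As $u^0$ is independent of $m_0$,
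$$\mathbb E[m_0|u(0)|^2]-\bar m\,\mathbb E|u(0)|^2=\mathbb E\big[m_0(|u(0)|^2-|u^0(0)|^2)\big].$$
Hardy's inequality and (8) give $|(G\mathcal D^*)(0,0)|\lesssim1+\Theta(0)\prec1$. By (4) and (11), the right-hand side above is then $O_\prec(\omega)$. Thus $\Gamma=2\eta\,\mathrm{Var}\,u(0)+O_\prec(\eta\omega)$, and the last term is $o(\omega^4)$. ∎

In this window of times the rate does not depend on $\eta$ to leading order, and it has no logarithmic correction. For pure mass disorder and a single sound velocity, (21) reduces to the coefficient $\mathrm{Var}(m_0)/(4\pi\bar m^2c^3)$ of Klemens [4].

For elastic disorder, (21) keeps the form of the Born approximation, but with the relaxed velocities and the fluctuations of the relaxed moduli. It contains the non-affine motion to all orders. In the scalar problem, the analogue of $\mathbb E\Delta^2$ gives the sample-to-sample variance of the effective conductance [19]. Formula (21) is thus an exact counterpart, with no fitted constant, of the relation observed in [7].

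## 4. Temperature laws for the Thermal conductivity

### 4.1. Green–Kubo expression

The harmonic heat current is built from the operators $V_j=i[K,x_j]$, which act on plane waves as $\partial_jK_k$. Let $\mathrm{Tr}\,O=\mathbb E\,\mathrm{tr}\,O(0,0)$ be the trace per site of the infinite network. When the modes have a linewidth $\eta$, the Green–Kubo conductivity in its Kubo–Greenwood form is
$$\kappa=\int_0^\infty C_v(\omega/T)\,\sigma(\omega,\eta)\,d\omega,\qquad\sigma=\frac1{3\pi}\sum_j\mathrm{Tr}\,[V_j\,\mathrm{Im}G\;V_j\,\mathrm{Im}G], \tag{22}$$
with $C_v(x)=x^2/(4\sinh^2(x/2))$. The function $\sigma$ is the density of states times the diffusivity. Its definition involves no mean-free path, and the disorder average is taken on the whole product.

Let $E(d\lambda)$ be the spectral measure of $(M^{-1/2}KM^{-1/2})^{1/2}$, and $\tilde V_j=M^{-1/2}V_jM^{-1/2}$. Pairs of eigenmodes are weighted by the finite positive measure $d\mathcal M=\frac13\sum_j\mathrm{Tr}[\tilde V_jE(d\lambda)\tilde V_jE(d\lambda')]$. Then
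$$\sigma=\frac1\pi\iint J(\lambda)J(\lambda')\,d\mathcal M,\qquad J(\lambda)=\frac{2\omega\eta}{[(\lambda-\omega)^2+\eta^2]\,[(\lambda+\omega)^2+\eta^2]}. \tag{23}$$
The Allen–Feldman formula with Lorentzian broadening, as used in simulations [3, 11], reads in infinite volume
$$\kappa_{AF}=\pi\iint C_v(\lambda/T)\,\frac{L_{2\eta}(\lambda-\lambda')}{4\lambda\lambda'}\,d\mathcal M. \tag{24}$$

### 4.2. Contribution of the propagons

**Theorem 3.** *On $\mathcal Z$ one has $\sigma\lesssim\omega^2/\eta$. If $\omega\to0$ and $\eta/\omega\to0$ in $\mathcal Z$, then*
$$\sigma(\omega,\eta)=(s+o(1))\,\frac{\omega^2}\eta,\qquad s=\frac I{48\pi^3}. \tag{25}$$

This is the kinetic formula, with lifetime $1/2\eta$ and the relaxed velocities. For an isotropic medium, $s=(1/c_L+2/c_T)/12\pi^2$.

*Proof.* Fix $j$, and put $X=G^*V_jG$ and $\|O\|_{HS}^2=\mathrm{Tr}\,O^*O$. By Plancherel's identity, $\|O\|_{HS}^2=\int_k\|O_k1\|_2^2$. Since $\mathrm{Im}\,G=2\omega\eta\,GMG^*$, the trace in (22) equals
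$$(2\omega\eta)^2\,\mathrm{Tr}(MXMX). \tag{26}$$

*Step 1: upper bound.* By (14) and (17),
$$\|G\|_{HS}^2=\int_k\|\psi_k\bar G\|_2^2\lesssim\eta^{-1}+O_\prec(\theta^2/\omega^4)\lesssim\eta^{-1}.$$
Write $V_j=\nabla'^*A\nabla+\nabla^*A\nabla'$, where $\nabla'u(x)=(ie_j\,u(x+e))_e$ is bounded. In $\|X\mathcal D^*\|_{HS}$, the first term contributes at most $C\|G\|_{HS}\|\mathcal DG\mathcal D^*\|$. By Hölder's inequality for the trace, the second contributes at most
$$C\|G^*\mathcal D^*\mathcal DG\|_{HS}\lesssim\|G^*(K+\omega^2M)G\|_{HS}.$$
Using (2) in both terms,
$$\|X\mathcal D^*\|_{HS}\lesssim\omega\,\eta^{-3/2}. \tag{27}$$
In particular $\|X\|_{HS}^2\lesssim\eta^{-3}$, which gives $\sigma\lesssim\omega^2/\eta$.

*Step 2: the masses can be averaged.* Let $N_x=\|M^{1/2}X\delta_x\|$, so that $\mathrm{Tr}(MXMX)=\mathbb E[m_0N_0^2]$. By (27), $\|N_e-N_0\|_2\lesssim\omega\eta^{-3/2}$ for unit vectors $e$. Stationarity then gives
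$$\mathbb E[m_0N_0^2]=\mathbb E[(Sm)(0)\,N_0^2]+O(\ell\omega\eta^{-3}).$$
Take $\ell\simeq\omega^{-1/2}$. Then $(Sm)(0)=\bar m+o(1)$ outside an event whose probability is smaller than any power of $\omega$, while $N_0\le\omega^{-C}$ always. One factor $M$ may thus be replaced by $\bar m$. The same argument, with $N_x=\|X\delta_x\|$, removes the other:
$$\mathrm{Tr}(MXMX)=\bar m^2\|X\|_{HS}^2+o(\eta^{-3}). \tag{28}$$

*Step 3: large wave vectors are negligible.* Fix a large $Q$. By (27), the region $|k|\ge Q\omega$ contributes $O(Q^{-2}\eta^{-3})$ to $\|X\|_{HS}^2$. By (2) and (11), $\|X_k1\|_2\lesssim\langle k\rangle|\bar G|/(\omega\eta)$. With (12), the region $C_1\omega\le|k|\le Q\omega$ contributes $O(Q/\omega\eta^2)=o(\eta^{-3})$. Letting $Q\to\infty$, only $|k|\le C_1\omega$ remains.

*Step 4: the current of a long wave.* Call a family $Y\in L^2$ negligible if $\|G_k^*Y\|_2=o(1/\eta)$. By (2), this holds for terms of size $o(\omega)$, for $\nabla_k^*$ applied to terms of size $o(1)$, and for $K_kg$ with $g$ fixed. Since $\nabla_k-\nabla_0=O(\omega)$, approximation gives two more cases:

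- $\nabla_k^*A_0Y$ with fixed $Y\in\mathcal P$ is negligible, because $Y$ is a limit of gradients $\nabla_0g$.
- $\omega(Z-\mathbb EZ)$ with fixed $Z\in L^2$ is negligible, because by ergodicity the range of $\nabla_0^*$ is dense among centred variables.

Let $\hat e_j$ be the $j$-th unit vector. By Lemma 3 and the first case, up to negligible terms,
$$(\partial_jK_k)\psi_kb\equiv i\nabla_k^*A_0\Pi(\hat e_j\otimes b)+i(\partial_j\nabla_k)^*_{k=0}\,A_0\Pi(k\otimes b).$$
The static equation allows us to replace $\nabla_k^*$ by $\nabla_k^*-\nabla_0^*$. Both terms are then linear in $k$, up to $O(\omega^2)$. By the second case they can be replaced by their expectations, which add up to $\partial_j\bar A(k)b$.

Finally $G_k^*1=\psi_k'\bar G^*$, with $\psi_k'=1+o(1)$ and $|\bar G^*\partial_j\bar A|\lesssim1/\eta$. Hence, in $L^2$,
$$X_k1=G_k^*(\partial_jK_k)\psi_k\bar G=\bar G^*\,\partial_j\bar A\,\bar G+o(|\bar G|/\eta).$$
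By (17) and (19), $\eta^3\sum_j\|X\|_{HS}^2\to I/(64\pi^2\bar m^2)$. Inserting this in (26) and (28) gives (25). ∎

### 4.3. Low-temperature laws and divergence of the harmonic conductivity

We consider two linewidths in (22). A constant $\eta$ represents a finite observation time or a numerical broadening, and is also the usual model for boundary scattering. The choice $\eta=\zeta\omega\tanh(\omega/2T)$ represents resonant absorption by two-level systems [22].

**Theorem 4.** *Fix a small $\delta>0$.*

*(a) For constant $\eta\to0$, with $T/\eta\to\infty$ and $T\le\eta^{1/4+\delta}$,*
$$\kappa=\Big(\frac{4\pi^4}{15}\,s+o(1)\Big)\frac{T^3}\eta .$$

*(b) For small constant $\eta$ and all $T\ge\eta^{1/4}$,*
$$\kappa\gtrsim\eta^{-1/4+\delta}.$$
*At every fixed $T>0$, the same bound holds for $\kappa_{AF}$ as $\eta\to0$.*

*(c) For $\eta=\zeta\omega\tanh(\omega/2T)$ with $\zeta\to0$, uniformly in $0<T\le\zeta^{1/3+\delta}$,*
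$$\kappa=(\pi^2s+o(1))\,\frac{T^2}\zeta .$$

*Proof.* Two bounds outside $\mathcal Z$ follow from (23). First, $\sigma\lesssim(\omega\eta)^{-2}$ at all frequencies. Second, for $\omega\le\eta$ the function $J$ is at most a constant times its value at $\omega=\eta$. In that range, $\sigma(\omega,\eta)\lesssim\sigma(\eta,\eta)\lesssim\eta$.

(a) Let $\omega_*=\eta^{1/4+\delta/2}$. The frequencies $\omega\le\eta$ contribute $O(\eta^2)=o(T^3/\eta)$. Those above $\omega_*$ are negligible, because $C_v$ decays exponentially and $\omega_*/T\ge\eta^{-\delta/2}$. The others lie in $\mathcal Z$ if $\varepsilon$ is small. Theorem 3 and dominated convergence give the result, since $\int_0^\infty x^2C_v(x)\,dx=4\pi^4/15$.

(b) Let $\omega_*=\eta^{1/4+\delta/3}$. By Theorem 3,
$$\int_{\omega_*/2}^{\omega_*}\sigma\,d\omega\gtrsim\frac{\omega_*^3}\eta=\eta^{-1/4+\delta}.$$
Since $\sigma\ge0$, and $C_v\ge C_v(1)$ on this interval, the bound on $\kappa$ follows.

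For $\kappa_{AF}$, split (23) at $\lambda=T$. For $\lambda>T\ge2\omega_*$, we have $J(\lambda)J(\lambda')\lesssim T^{-4}$. For $\lambda\le T$, use $J(\lambda)\le\pi L_\eta(\lambda-\omega)/2\lambda$ in both factors, together with $L_\eta*L_\eta=L_{2\eta}$. This gives
$$\int_0^{\omega_*}\sigma\,d\omega\le\frac{\kappa_{AF}}{C_v(1)}+\frac{C\omega_*}{T^4},$$
and the last term tends to zero.

(c) Let $\omega_*=\zeta^{1/3+\delta/2}$. For $\omega\le\omega_*$, we have $\eta/\omega\le\zeta$ and $\eta\gtrsim\zeta\omega^2/\omega_*$. For small $\varepsilon$ and $\zeta$, the latter bound exceeds $\omega^{4-\varepsilon}$, so (25) holds uniformly. Relative to $T^2/\zeta$, the higher frequencies contribute at most
$$C\zeta^{-1}\omega_*^{-5}\,(\omega_*/T)\,e^{-\omega_*/2T},$$
which tends to zero. An integration by parts gives $\int_0^\infty xC_v(x)\coth(x/2)\,dx=3\int_0^\infty C_v(x)\,dx=\pi^2$. ∎

Statement (b) proves, for these networks, the divergence argued for in [11]. Its exponent matches, up to $\delta$, the value $1/4$ given by the kinetic integral $\int\omega^2d\omega/(B\omega^4+2\eta)$. Statement (c) has the form familiar from the tunneling model [22]. It shows that harmonic disorder of any finite contrast enters this law only through the relaxed sound velocities, up to temperatures $\zeta^{1/3+\delta}$.

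## 5. Conclusion

In a stable harmonic network with independent disorder, long waves stay coherent almost up to the time $\omega^{-4}$, whatever the contrast. They are scattered at the rate $B\omega^4$, where $B$ is fixed by the static response through (21). Before that time they carry heat exactly as the kinetic formula predicts. The propagon picture of [2] thus follows from the equations of motion in this range.

Its consequence for the temperature dependence differs from the one proposed in [2]. With a constant linewidth, the low-temperature exponent is 3. When the linewidth is removed, the conductivity becomes infinite at every temperature. Within this class of solids, a harmonic $T^2$ fit cannot be a bulk law independent of the low-frequency cutoff. An additional damping is needed, and that of two-level systems, taken here as an input, is sufficient.

The results have two limits. We do not control times beyond $\omega^{-4}$, so Theorem 4(b) has no matching upper bound, and neither the plateau nor the rise due to diffusons is derived. Also, independence excludes long-range stress correlations [8], and uniform stability excludes soft spots arbitrarily close to an instability. Both are discussed for quenched glasses, and the proofs would have to be extended to include them.
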